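\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{bigthm}{Theorem}
\renewcommand{\thebigthm}{\Alph{bigthm}}

\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Out}{Out}
\DeclareMathOperator{\Alt}{Alt}
\DeclareMathOperator{\Ess}{Ess}
\newcommand{\F}{\mathbb{F}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\ev}{\mathrm{ev}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Degree bounds in group cohomology]{The cohomology ring of a finite group is generated in degrees $O(\sqrt{|G|})$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
\noindent
Let $G$ be a finite group. Then the mod-$p$ cohomology ring of~$G$ has generators
in degrees at most $(2+O(p^{-1/4}))\sqrt{|G|}$ and relations in degrees at most
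twice this, the implied constant being absolute. The previous bounds, due to
P.~Symonds, are linear in~$|G|$. The exponent $1/2$ is optimal for every~$p$, and
for odd~$p$ the leading constant cannot be lowered.
\end{abstract}

\maketitle

\section*{Introduction}
\noindent
Let $G$ be a finite group and $k$ a field of characteristic~$p$. By the
Evens--Venkov theorem the ring $H^*(G,k)$ is finitely presented, and a basic
question is how far out its generators and relations can lie. Carlson's
completion tests~\cite{Carlson}, Green's theorem on the essential
ideal~\cite{Green} and Benson's regularity conjecture~\cite{Benson:Dickson} all
arose from the need to answer this question in computations.

Symonds proved Benson's conjecture, and deduced that for $G\neq1$ there are
generators in degrees at most $|G|-1$ and relations in degrees at most
$2(|G|-1)$ (Proposition~0.3 in~\cite{Symonds:Reg}). To our knowledge these are the
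best published bounds in terms of~$|G|$. In this paper we find the true
order of magnitude.

\begin{bigthm}
\label{ThmA}
There is an absolute constant $c$ with the following property. Let $G$ be a
finite group and $k$ a field of characteristic~$p$, and set
\[
b=(2+cp^{-1/4})\sqrt{|G|}\,.
\]
Then the graded commutative $k$-algebra $H^*(G,k)$ has a presentation with
generators in degrees at most~$b$ and relations in degrees at most~$2b$.
If $G$ is a $p$-group, one may take $b=2\sqrt{|G|}/(\sqrt p-1)$ instead.
\end{bigthm}

\noindent
For odd $p$ and $q=p^f$ with $f\geq2$, the group $\F_q\rtimes\F_q^\times$ of order
$q(q-1)$ needs a generator in degree $2(q-1)$, and has no presentation confined to
degrees below $4(q-1)$. So neither of the constants $2$ and~$4$ can be lowered.
For $p=2$ the same holds with the degrees halved; see Lemma~\ref{lemma:sharp}.

Theorem~\ref{ThmA} will follow from a statement about the cohomology
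variety~$V_G$.

\begin{bigthm}
\label{ThmB}
With the notation of Theorem~\ref{ThmA}, assume $k$ algebraically closed. Let
$Z(D)\subseteq V_G$ be the common zero set of all classes of positive even degree
at most~$D$. Then
\[
\sum_{D\geq0}\dim Z(D)\leq b\,.
\]
\end{bigthm}

The Chern classes of the irreducible representations show that $Z(D)=\{0\}$ for
$D\geq2\sqrt{|G|}$. This already bounds the sum by $2r\sqrt{|G|}$, where $r$ is the
$p$-rank of~$G$. The work lies in removing the factor~$r$, and Chern classes
cannot do this: for $\F_q\rtimes\F_q^\times$ they all restrict to zero on $\F_q$ in
positive degrees below~$q$. We use Evens norms of Frobenius twisted classes to
build parameters whose degrees decrease geometrically. This deals with groups
acting on a vector space of small dimension over a large field, and the remaining
groups turn out to have smaller parameters anyway. The proof uses the
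classification of finite simple groups, except in the case of $p$-groups.

In \S\ref{section:algebra} we pass from Theorem~\ref{ThmB} to Theorem~\ref{ThmA}
using Symonds' regularity theorem, and reduce Theorem~\ref{ThmB} to a question
about one minimal normal subgroup. The group theory we need is
in~\S\ref{section:linear}, and the parameters are constructed
in~\S\ref{section:minimal}. Extending $k$ does not alter the degrees in a minimal
presentation, so we assume that $k$ is algebraically closed and omit it from the
notation. All constants implied by $O(\cdot)$ are absolute.

\section{Regularity and commutative algebra}
\label{section:algebra}
\noindent
Write $V_G$ for the maximal ideal spectrum of the even degree subring $H^{\ev}(G)$,
and $\mm$ for the ideal of positive degree elements. For $M\leq G$ let
$Z(G,M;D)\subseteq V_M$ be the common zero set of the restrictions of all classes
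in $H^i(G)$ with $i$ even and $0<i\leq D$. This is $\{0\}$ for large $D$, since
$H^*(M)$ is finite over $H^*(G)$. Set
\[
w(G,M)=\sum_{D\geq0}\dim Z(G,M;D),\qquad w(G)=w(G,G).
\]
So Theorem~\ref{ThmB} says that $w(G)\leq b$. For $j\geq1$ let $D_j$ be the least
$D$ with $\dim Z(D)<j$. Then $D_1\geq D_2\geq\cdots$ and $w(G)=\sum_jD_j$.

Symonds' theorem (Corollary~0.2 in~\cite{Symonds:Reg}) states that the local
cohomology module $H^i_\mm(H^*(G))$ vanishes in degrees greater than~$-i$. The
next lemma refines the usual way of extracting degree bounds from this
(see \cite{Benson:Dickson} and Proposition~2.1 in~\cite{Symonds:Inv}). Its point is
that the number of classes used does not enter the bound.

\begin{lemma}
\label{lemma:koszul}
Let $N$ be a finitely generated graded $H^{\ev}(G)$-module such that every
$H^i_\mm(N)$ vanishes in positive degrees. Let $P$ be the polynomial algebra on a
homogeneous basis $x_1,\ldots,x_m$ of the part of $\mm$ in degrees at most~$D_1$.
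Then $N$ is finite over $P$, and $\Tor_i^P(N,k)$ vanishes in degrees greater than
$w(G)+iD_1$.
\end{lemma}

\begin{proof}
Finiteness holds because $Z(D_1)=\{0\}$. Order the $x_t$ by increasing degree, and
let $K_t$ be the Koszul complex of $N$ on $x_1,\ldots,x_t$, placed in
cohomological degrees $-t,\ldots,0$. Put $D_j=D_1$ for $j\leq0$, and
$\tau_n=\sum_{j>n}D_j$ for $n\in\mathbb Z$. We claim that the local
hypercohomology $H^n_\mm(K_t)$ vanishes in degrees greater than~$\tau_n$.

For $t=0$ this is the hypothesis. For $t>0$ set $d=\deg x_t$. There is an exact
sequence
\[
H^n_\mm(K_{t-1})\longrightarrow H^n_\mm(K_t)\longrightarrow
H^{n+1}_\mm(K_{t-1})(-d).
\]
As $\tau_n=\tau_{n+1}+D_{n+1}$, it suffices to show that $d\leq D_{n+1}$ whenever
the right hand term is nonzero. For $n<0$ this is clear. Suppose $n\geq0$. The
cohomology of $K_{t-1}$ is annihilated by $x_1,\ldots,x_{t-1}$, so it is supported
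on $Z(d-1)$. It lies in cohomological degrees at most zero. By Grothendieck's
vanishing theorem and the hypercohomology spectral sequence,
$H^{n+1}_\mm(K_{t-1})\neq0$ forces $\dim Z(d-1)\geq n+1$. That is, $d\leq D_{n+1}$,
and the claim follows.

The cohomology of $K_m$ has finite length, so
$H^{-i}_\mm(K_m)=H^{-i}(K_m)=\Tor_i^P(N,k)$. Finally $\tau_{-i}=w(G)+iD_1$.
\end{proof}

\begin{lemma}
\label{lemma:presentation}
$H^*(G)$ has a presentation with generators in degrees at most $w(G)$ and
relations in degrees at most $2w(G)$.
\end{lemma}

\begin{proof}
By Symonds' theorem, Lemma~\ref{lemma:koszul} applies to $N=H^*(G)$. So this
$P$-module has generators $1,y_1,\ldots,y_l$ in degrees at most $w(G)$, and
relations in degrees at most $w(G)+D_1\leq2w(G)$. The $x_t$ and the $y_i$ generate
the algebra. As defining relations one may take the module relations, together
with an expression for each $y_iy_j$ as a $P$-linear combination of
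$1,y_1,\ldots,y_l$.
\end{proof}

\noindent
The following is a quantitative form of an argument in \S2
of~\cite{Symonds:Rank}.

\begin{lemma}
\label{lemma:additive}
If $M$ is normal in $G$, then $w(G)\leq w(G/M)+w(G,M)$.
\end{lemma}

\begin{proof}
Let $\pi\colon V_G\to V_{G/M}$ be induced by inflation. By Quillen's
theorem~\cite{Quillen}, each point of $V_G$ comes from some $v\in V_E$ with $E$
elementary abelian. If the point lies in $\pi^{-1}(0)$, then $v$ maps to $0$ in
$V_{EM/M}$, because the map of cones $V_{EM/M}\to V_{G/M}$ is finite. Hence $v$
comes from $V_{E\cap M}$. So $\pi^{-1}(0)$ lies in the image of~$V_M$.

Now $\pi$ maps $Z(D)$ into $Z'=Z(G/M,G/M;D)$. Choose $\dim Z'$ homogeneous classes
of positive degree on $G/M$ whose only common zero on $Z'$ is~$0$. The subset of
$Z(D)$ where their inflations vanish lies in $\pi^{-1}(0)$, and therefore in the
image of $Z(G,M;D)$. By Krull's height theorem,
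$\dim Z(D)\leq\dim Z'+\dim Z(G,M;D)$. Now sum over~$D$.
\end{proof}

\section{Linear groups}
\label{section:linear}
\noindent
We use the following facts about finite simple and quasisimple groups. Except where
another reference is given, they can be read off from Chapter~5 of~\cite{KL}.
\begin{enumerate}
\item[(S1)]
A nonabelian simple group $S$ is generated by two elements~\cite{AG}, satisfies
$|\Out S|=O(\log|S|)$, and has a proper subgroup of index $O(|S|^{3/7})$
(for groups of Lie type, see Table~4 in~\cite{GMPS}).
\item[(S2)]
With finitely many exceptions, a quasisimple group $L$ is a central extension of an
alternating group, or is of \emph{Lie type}, by which we mean a central quotient of
a simply connected group ${}^tX_l(u)$. In the second case $|L|\leq u^{O(l^2)}$. If
$l>12$, then $L/Z(L)$ contains $\Alt(m)$ for some $m\geq l/2-1$.
\item[(S3)]
With finitely many exceptions, if $L$ is of Lie type and $p\nmid u$, then its
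nontrivial irreducible modules over $k$ have dimension at least
$(u-1)/2$~\cite{LS}.
\item[(S4)]
Let $L$ be of Lie type with $p\mid u$, and let $B=U\rtimes T$ be a Borel subgroup.
Then $|T|\geq(u-1)/(l+1)$, and the fixed space of $U$ on an irreducible
$kL$-module is a line~\cite{Curtis}. Suppose $p\geq5$, and let $h$ be the Coxeter
number of~$X_l$. Then nontrivial irreducible $kL$-modules have dimension at
least~$h$. Moreover $|T|\geq(u-1)^l/(l+1)$, and $|L:B|$ is at most $u^{lh/2}$ times
the order of the Weyl group.
\end{enumerate}

Let $X$ be a finite $\F_p$-vector space and $W\leq GL(X)$ an irreducible group. For
$0\neq\lambda\in X$ define
\[
\rho(\lambda)=\frac{|W\lambda|}{|X|\cdot|W_\lambda|_{p'}}<1,
\]
where $|W_\lambda|_{p'}$ is the $p'$-part of the order of the stabilizer.

Suppose that $W$ is primitive, that is, it preserves no nontrivial direct sum
decomposition of~$X$. Choose a subfield $F$ of $\End(X)$ which is maximal subject
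to being normalized by~$W$. Write $|F|=q=p^f$ and $n=\dim_FX$. Then $W$ acts
semilinearly, and its $F$-linear elements form a normal subgroup $W_0$ of index at
most~$f$. The next lemma says that $\rho$ usually takes a small value. Step~1 of
the proof is the standard analysis of primitive linear groups.

\begin{lemma}
\label{lemma:linear}
There is an absolute constant $c_0$ such that, if $W$ is primitive and
$\max(n,p)\geq c_0$, then one of the following holds:
\begin{enumerate}
\item $\rho(\lambda)\leq n^{-4}$ for some $\lambda\neq0$;
\item $n=2$ and $|W|\geq q^3/4$.
\end{enumerate}
\end{lemma}

\begin{proof}
Assume that (1) fails. Then $n\geq2$, and for all $\lambda\neq0$ we have
\begin{equation}
\label{eq:bad}
|W_\lambda|_{p'}<n^4\qquad\text{and}\qquad|W\lambda|>q^n/n^4.
\end{equation}

\emph{Step 1: the generalized Fitting subgroup.}
Let $N\leq W_0$ be normal in~$W$, and let $A$ be its $F$-span in $\End_F(X)$. Then
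$W$ normalizes~$A$. By irreducibility $A$ is semisimple, and by primitivity its
centre is a field. By maximality this field is~$F$. So $A$ is a matrix algebra
over~$F$, and $X$ is a sum of copies of one faithful absolutely irreducible
$FN$-module. In particular, if $N$ is abelian then it lies in
$C=W_0\cap F^\times$.

Let $N$ be the Fitting subgroup of~$W_0$, so that $Z(N)=C$. If $N$ had class
$j\geq3$, then $\gamma_{j-1}(N)$ would be abelian and hence central, which is
absurd. So $[N,N]\leq C$. Representatives of distinct cosets of $C$ in $N$ are
therefore eigenvectors, with distinct characters, for the conjugation action of
$N$ on $\End_F(X)$. Hence $|N:C|\leq n^2$.

Let $L_1,\ldots,L_t$ be the components of~$W_0$. A faithful irreducible module for
their product is a tensor product of $t$ nontrivial factors, so $t\leq\log_2n$.
The generalized Fitting subgroup $J=NL_1\cdots L_t$ contains its centralizer
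in~$W_0$, which is therefore~$C$. By (S1), $J$ is generated by $C$ and at most
$4\log_2n$ further elements. Each of these has at most $n|J:C|$ conjugates
under~$W_0$, because at most $n$ elements in a coset of $C$ have a given
determinant. So
\begin{equation}
\label{eq:order}
|W|\leq fq\,(n|J:C|)^{4\log_2n},\qquad
|J:C|\leq n^2\prod_i|L_i/Z(L_i)|.
\end{equation}

\emph{Step 2: the components.}
Suppose that $L_i/Z(L_i)$ contains $\Alt(m)$ with $m\geq8$. Pick
$r\in\{5,7\}$ with $r\neq p$. The Schur multiplier of $\Alt(m)$ has order two, so
$L_i$ contains an elementary abelian group of order $r^{\lfloor m/7\rfloor}$. This
acts on an irreducible submodule of $X$ through a cyclic quotient, so a subgroup
of index at most $r$ fixes a nonzero vector. By \eqref{eq:bad}, $m=O(\log n)$. By
(S2), components of Lie type have rank $O(\log n)$.

Let $E$ be the product of those components which are of Lie type in
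characteristic~$p$. By (S2) and (S3), every other component has a simple quotient
of order $\exp(O(\log^3n))$.

Suppose $E\neq1$, and let $B=U\rtimes T$ be the product of Borel subgroups of its
components. Let $n_1\geq2$ be the dimension of the irreducible $FE$-submodules
of~$X$. By Step~1 and (S4), the fixed space $X^U$ has dimension $n/n_1$, and $T$
acts on it through a single character $T\to F^\times$. The kernel of this character
is a $p'$-group which fixes a nonzero vector. So by \eqref{eq:bad},
\begin{equation}
\label{eq:torus}
|T|<n^4q.
\end{equation}
By (S4), each component of $E$ has $u\leq q^{O(\log n)}$, and so has order at most
$q^{O(\log^3n)}$.

Whether or not $E=1$, \eqref{eq:order} now gives $|W|\leq q^{O(\log^5n)}$. As
$|W|>q^n/n^4$, it follows that $n$ is bounded by an absolute constant.

\emph{Step 3: large primes.}
It remains to show that (2) holds if $p$ is sufficiently large. If $E=1$ then
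\eqref{eq:order} gives $|W|=O(fq)$, which contradicts \eqref{eq:bad} for large~$p$.
So $E\neq1$. By the Frattini argument $W=E\,N_W(U)$, and both $N_W(U)$ and $B$
preserve~$X^U$. Hence for $0\neq\lambda\in X^U$,
\begin{equation}
\label{eq:orbit}
q^n/n^4<|W\lambda|\leq|E:B|\,q^{n/n_1}.
\end{equation}
Each component of $E$ has Coxeter number at most~$n_1$. Since $n$ is bounded, (S4)
and \eqref{eq:torus} give $|E:B|=O(|T|^{n_1/2})=O(q^{n_1/2})$. For
$2\leq n_1\leq n$ one has $n_1/2+n/n_1\leq1+n/2$. So for large $p$,
\eqref{eq:orbit} forces $n=2$.

Then $E$ is a single component of type $A_1(u)$. Here $u=|U|\leq q$, since $q$ is
the order of a Sylow $p$-subgroup of $GL_2(q)$. Now \eqref{eq:orbit} reads
$q/16<u+1$. As $u$ and $q$ are powers of the large prime~$p$, we get $u=q$. So
$|W|\geq|PSL_2(q)|\geq q^3/4$.
\end{proof}

\section{Minimal normal subgroups}
\label{section:minimal}
\noindent
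Throughout this section $M$ is a minimal normal subgroup of~$G$. If $p\nmid|M|$
then $w(G,M)=0$. The nonabelian case needs nothing more than Chern classes.

\begin{lemma}
\label{lemma:nonabelian}
If $M$ is nonabelian, then $w(G,M)=O(p^{-1/20}\sqrt{|G|})$.
\end{lemma}

\begin{proof}
Write $M=S^t$ with $S$ simple. Let $\delta$ be the index in $\Aut S$ of a largest
proper subgroup of~$S$. Through $\Aut M=\Aut(S)\wr\operatorname{Sym}(t)$, the
group $G$ has a permutation representation of degree $t\delta$ which is faithful
on~$M$. By Venkov's argument (\S3.10 in~\cite{Benson:II}), $H^*(M)$ is finite over
the Chern classes of this representation. So $Z(G,M;2t\delta)=\{0\}$. As
$\dim V_M\leq\log_2|M|$, (S1) gives
\[
w(G,M)\leq2t^2\delta\log_2|S|=O\bigl(t^2|S|^{3/7}\log^2|S|\bigr)=O(|M|^{9/20}).
\]
We may assume that $p$ divides $|M|$, and then $|M|^{9/20}\leq p^{-1/20}\sqrt{|G|}$.
\end{proof}

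From now on $M$ is an elementary abelian $p$-group of rank~$a$. Set
$X=\Hom(M,\F_p)$ and $W=G/C_G(M)$, an irreducible subgroup of $GL(X)$. Let
$V=\Hom_{\F_p}(X,k)$, so that $k\otimes X$ is the space of linear forms on~$V$.
The Bockstein identifies $k[V]$ with a subalgebra of $H^{\ev}(M)$ over which
$H^*(M)$ is finite. Degrees in $k[V]$ will be polynomial degrees, which are half
the cohomological ones.

For $M\leq H\leq G$ let $R_H$ be the graded algebra of those elements of $k[V]$
which are restrictions of classes on~$H$. For $0\neq v\in V$ let $d(v)$ be the
least positive degree of a homogeneous element of $R_G$ which does not vanish
at~$v$. Note that $d(gv)=d(v)$, and that $d(v)\leq\deg x$ for any $x\in R_G$ with
$x(0)=0$ and $x(v)\neq0$. Let $d_j$ be the least $d$ such that the closed set
$\{0\}\cup\{v\neq0:d(v)>d\}$ has dimension less than~$j$. The finite map $V_M\to V$
sends $Z(G,M;2d)$ into this set, so
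\begin{equation}
\label{eq:wd}
w(G,M)\leq2(d_1+\cdots+d_a).
\end{equation}

Write $e(H)$ for the largest power of $p$ whose square divides $|H:M|$. We have
two sources of elements of~$R_H$. The second goes back to Evens' proof of finite
generation.

\begin{lemma}
\label{lemma:supply}
Let $M\leq H\leq K\leq G$.
\begin{enumerate}
\item
If $H$ fixes a subspace $\Lambda\subseteq X$ pointwise, then $\ell^{e(H)}\in R_H$
for all $\ell\in k\otimes\Lambda$.
\item
Let $x\in R_H$, not necessarily homogeneous, with $x(0)=0$. Suppose that
$(gx)(v)\neq0$ for exactly $m\geq1$ cosets $gH$ in~$K$. Let $y$ be the $m$th
elementary symmetric function in the $gx$, for $gH\in K/H$. Then $y\in R_K$,
$y(0)=0$, $y(v)\neq0$ and $\deg y\leq m\deg x$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) Set $e=e(H)$, and let $Q$ be a Sylow $p$-subgroup of~$H$. View
$\mu\in\Lambda$ as a complex character of~$M$, and let $\chi$ be an irreducible
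character of $Q$ lying over it. Then $\chi|_M=\chi(1)\mu$, so
$\chi(1)^2\leq|Q:M|$ by Frobenius reciprocity. Hence $\chi(1)$ divides~$e$, and a
power of the top Chern class of $\chi$ restricts to~$\mu^e$. The transfer of this
class to $H$ restricts to $|H:Q|\mu^e$. So $\mu^e\in R_H$. The result follows
because $e$ is a power of~$p$.

(2) Let $\xi\in H^{\ev}(H)$ restrict to~$x$, and let $\tau\in k$. By the double
coset formula (\S6.1 in~\cite{Evens}), the Evens norm of $1+\tau\xi$ from $H$ to
$K$ restricts to $\prod_{gH}(1+\tau\,gx)$ on~$M$. As $k$ is infinite, the
coefficient $y$ of $\tau^m$ lies in~$R_K$. Its value at $v$ is the product of the
$m$ nonzero values $(gx)(v)$.
\end{proof}

\begin{lemma}
\label{lemma:first}
Let $0\neq\lambda\in X$ and $\rho=\rho(\lambda)$. Then
$d(v)\leq\sqrt{\rho|G|}$ for all $v\neq0$. Also
$e(G_\lambda)|X|\leq\sqrt{|G|/\rho}$.
\end{lemma}

\begin{proof}
Set $e=e(G_\lambda)$. Since $G_\lambda/M$ maps onto $W_\lambda$, we have
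\[
e^2\leq\frac{|G_\lambda:M|}{|W_\lambda|_{p'}}
=\frac{|G|}{|W\lambda|\cdot|X|\cdot|W_\lambda|_{p'}}\,.
\]
So $e|W\lambda|\leq\sqrt{\rho|G|}$ and $e|X|\leq\sqrt{|G|/\rho}$. The orbit
$W\lambda$ spans~$X$, so some conjugate of $\lambda$ is nonzero at~$v$. Applying
Lemma~\ref{lemma:supply} to $\lambda^e\in R_{G_\lambda}$ gives
$d(v)\leq e|W\lambda|$.
\end{proof}

For the next two lemmas assume that $W$ is primitive, and let $F,q,f,n$ be as
in~\S\ref{section:linear}. Let $G_0$ be the preimage of $W_0$ in~$G$, and embed
$F$ in~$k$. Then
\[
V=\bigoplus_{i\in\mathbb Z/f}V_i,\qquad
V_i=\{v:v(\alpha\mu)=\alpha^{p^i}v(\mu)\text{ for all }\alpha\in F,\ \mu\in X\}.
\]
Each $V_i$ has dimension~$n$. The group $G_0$ preserves each summand, and $G/G_0$
permutes the summands freely by translating the index. Write $v_i$ for the
component of $v$ in~$V_i$. The projection onto $V_i$ is given by an idempotent of
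$k\otimes F$, so the linear form $v\mapsto v_i(\lambda)$ lies in
$k\otimes F\lambda$.

Define the \emph{spread} of $v\neq0$ to be the largest distance, in the cycle
$\mathbb Z/f$, between two indices $i$ with $v_i\neq0$. A vector of spread $s$ has at
most $2s+1$ nonzero components. So the vectors of spread less than $s$ form a set
of dimension at most $(2s-1)n$. The main step of the proof is that $d(v)$ decays
exponentially with the spread.

\begin{lemma}
\label{lemma:decay}
Let $0\neq\lambda\in X$. If $v$ has spread $s\geq1$, then
\[
d(v)\leq\eps_s\,\rho(\lambda)^{1/4}\sqrt{|G|},\qquad
\text{where }\eps_s=(12s\,p^{-s})^{1/4}.
\]
\end{lemma}

\begin{proof}
Choose $i$ with $v_i$ and $v_{i+s}$ both nonzero, and note that $2s\leq f$. Since
$W\lambda$ spans~$X$, we may replace $v$ by a conjugate and assume that
$v_i(\lambda)\neq0$. The group $H=G_0\cap G_\lambda$ fixes $F\lambda$ pointwise. Set
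$e=e(H)\leq e(G_\lambda)$, and define additive maps $\phi,\psi\colon X\to k$ by
\[
\phi(\mu)=v_i(\mu)^e,\qquad\psi(\mu)=v_{i+s}(\mu)^e.
\]
Let $\Gamma=X/(\ker\phi\cap\ker\psi)$, of order $p^\gamma$ say. The image
$\bar\lambda$ of $\lambda$ in $\Gamma$ is nonzero.

We first show that every function $\Gamma\to k$ is a polynomial in $\phi$ and
$\psi$ of degree at most $2p^{\gamma-s}$. The maps $\phi^{p^t}$ and $\psi^{p^t}$ for
$0\leq t<s$ are nonzero and lie in $2s$ distinct summands of~$V$, so they are
linearly independent. Choose $\alpha,\beta\geq s$, with $\alpha+\beta$ maximal, such
that the maps
\[
\phi^{p^t}\quad(0\leq t<\alpha),\qquad\psi^{p^t}\quad(0\leq t<\beta)
\]
are independent. They lie in $\Hom(\Gamma,k)$, so $\alpha+\beta\leq\gamma$. By
maximality their span contains $\phi^{p^\alpha}$ and $\psi^{p^\beta}$, so it is closed
under $p$th powers. Hence the monomials in these maps with all exponents below $p$
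span an algebra of functions on~$\Gamma$. This algebra contains $1$ and separates
points, so it contains every function. The monomials in question are the
$\phi^j\psi^{j'}$ with $j<p^\alpha$ and $j'<p^\beta$, and their degrees are less than
$p^\alpha+p^\beta\leq2p^{\gamma-s}$.

So there is a polynomial $\Phi$ of degree at most $2p^{\gamma-s}$ such that
$\Phi(\phi,\psi)$ is the characteristic function of~$\bar\lambda$. In particular
$\Phi(0,0)=0$. Define $x\in k[V]$ by
\[
x(z)=\Phi\bigl(z_i(\lambda)^e,\ z_{i+s}(\lambda)^e\bigr).
\]
Then $x\in R_H$ by Lemma~\ref{lemma:supply}(1). For $g\in G_0$ we have
$(gx)(v)=\Phi(\phi(g\lambda),\psi(g\lambda))$, which is nonzero exactly when
$g\lambda$ has image $\bar\lambda$ in~$\Gamma$. This happens for at least one and at
most $|X|/p^\gamma$ cosets $gH$ in~$G_0$. So Lemma~\ref{lemma:supply}(2) gives
$y\in R_{G_0}$ with
\[
y(0)=0,\qquad y(v)\neq0,\qquad\deg y\leq2e|X|\,p^{-s}.
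\]

By construction $y(z)$ depends only on $z_i$ and~$z_{i+s}$. So $(gy)(v)=0$ unless
$g^{-1}v$ has a nonzero component in $V_i$ or~$V_{i+s}$. As $G/G_0$ permutes the
summands freely, this leaves at most $2(2s+1)\leq6s$ cosets~$gG_0$. A second
application of Lemma~\ref{lemma:supply}(2) gives $d(v)\leq12s\,p^{-s}e|X|$. With
$\rho=\rho(\lambda)$, Lemma~\ref{lemma:first} now provides the two bounds
\[
d(v)\leq\sqrt{\rho|G|}\qquad\text{and}\qquad d(v)\leq12s\,p^{-s}\sqrt{|G|/\rho}\,.
\]
Take their geometric mean with weights $3/4$ and $1/4$.
\end{proof}

\begin{lemma}
\label{lemma:plane}
If $n=2$ and $|W|\geq q^3/4$, then $d_2=O(p^{-1/4}\sqrt{|G|})$.
\end{lemma}

\begin{proof}
The numbers $\eps_s$ do not increase with~$s$. So by Lemma~\ref{lemma:decay} we have
$d(v)\leq\eps_1\sqrt{|G|}$ unless $v$ lies in some~$V_i$. The elements of $V_i$ which
are not injective on $X$ vanish on some $F$-line, and so they form finitely many
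lines in~$V_i$. It therefore suffices to bound $d(v)$ for injective $v\in V_i$.

Set $K=C_G(M)$ and $e=e(K)$, and choose an $F$-basis $\lambda_1,\lambda_2$ of~$X$.
Define
\[
x(z)=\prod_{t=1}^2\ \prod_{\mu\in X\setminus\{\lambda_t\}}
\bigl(z_i(\lambda_t)^e-v(\mu)^e\bigr).
\]
Then $x\in R_K$ by Lemma~\ref{lemma:supply}(1), and $x(z)=0$ whenever $z_i=0$. So
$(gx)(v)=0$ for $g\notin G_0$. For $g\in G_0$, injectivity shows that $(gx)(v)\neq0$
exactly when $g$ fixes $\lambda_1$ and~$\lambda_2$, that is, when $g\in K$.
Lemma~\ref{lemma:supply}(2) therefore applies with $m=1$. Since
$e^2\leq|G|/(q^2|W|)$, we obtain $d(v)\leq2q^2e\leq4\sqrt{|G|/q}$.
\end{proof}

\begin{lemma}
\label{lemma:minimal}
For every minimal normal subgroup $M$ of~$G$, abelian or not,
\[
w(G,M)\leq\bigl(2+O(p^{-1/4})\bigr)\sqrt{|G|}\,.
\]
\end{lemma}

\begin{proof}
If $M$ is nonabelian, then Lemma~\ref{lemma:nonabelian} gives
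$w(G,M)\leq2\sqrt{|G|}$ for large~$p$, and $w(G,M)=O(\sqrt{|G|})$ for all~$p$. This
suffices. So we may assume that $M$ is an elementary abelian $p$-group, and
use~\eqref{eq:wd}.

Suppose that $W$ permutes the summands of a decomposition
$X=X_1\oplus\cdots\oplus X_t$ with $t\geq2$. For $0\neq\lambda\in X_1$ we have
$|W\lambda|\leq ap^{a/2}$, so $\rho(\lambda)\leq ap^{-a/2}$. By
Lemma~\ref{lemma:first},
\[
w(G,M)\leq2a^{3/2}p^{-a/4}\sqrt{|G|}=O(p^{-1/4}\sqrt{|G|}).
\]

Now suppose that $W$ is primitive, and let $\rho$ be the least value of
$\rho(\lambda)$. Since the vectors of spread less than $s$ form a set of dimension
at most $(2s-1)n$, Lemma~\ref{lemma:decay} gives
$d_j\leq\eps_s\rho^{1/4}\sqrt{|G|}$ for all $j>(2s-1)n$. Hence
\[
\sum_{j>n}d_j\leq2n\rho^{1/4}\sqrt{|G|}\,\sum_{s\geq1}\eps_s
=O\bigl(p^{-1/4}\,n\rho^{1/4}\sqrt{|G|}\bigr).
\]
Also $d_j\leq\sqrt{\rho|G|}$ for all~$j$, by Lemma~\ref{lemma:first}. By
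Lemma~\ref{lemma:linear} there are three cases.

If $\rho\leq n^{-4}$, then $d_1+\cdots+d_n\leq\sqrt{|G|}$ and $n\rho^{1/4}\leq1$. If
$n=2$ and $|W|\geq q^3/4$, then $d_1\leq\sqrt{|G|}$, and Lemma~\ref{lemma:plane}
bounds~$d_2$. In both cases $\sum_jd_j\leq(1+O(p^{-1/4}))\sqrt{|G|}$. In the
remaining case $n$ and $p$ are both less than~$c_0$. Then
$\sum_jd_j=O(\sqrt{|G|})$, which is also $O(p^{-1/4}\sqrt{|G|})$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{ThmA} and \ref{ThmB}]
By Lemma~\ref{lemma:presentation} it is enough to prove Theorem~\ref{ThmB}. Choose
a chief series $1=N_0<N_1<\cdots<N_m=G$. By Lemma~\ref{lemma:additive},
\[
w(G)\leq\sum_{i=1}^mw(G/N_{i-1},\,N_i/N_{i-1}).
\]
Only the chief factors of order divisible by $p$ contribute. If $N_i/N_{i-1}$ is
the $j$th of these, then $|G/N_{i-1}|\leq|G|/p^{j-1}$. So
Lemma~\ref{lemma:minimal} gives
\[
w(G)\leq\frac{2+O(p^{-1/4})}{1-p^{-1/2}}\sqrt{|G|}
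=\bigl(2+O(p^{-1/4})\bigr)\sqrt{|G|}\,.
\]

If $G$ is a $p$-group, then every chief factor is central of order~$p$, so
$a=1$ and $\rho=1/p$. By \eqref{eq:wd} and Lemma~\ref{lemma:first}, the $i$th term
of the sum is at most $2\sqrt{|G|/p^i}$. Hence $w(G)\leq2\sqrt{|G|}/(\sqrt p-1)$.
\end{proof}

\section{Concluding remarks}

\subsection*{Sharpness}
The examples mentioned in the introduction come from the invariant theory of
cyclic groups.

\begin{lemma}
\label{lemma:sharp}
Let $G=\F_q\rtimes\F_q^\times$ with $q=p^f$ and $f\geq2$. Set $\delta=2(q-1)$ if $p$
is odd, and $\delta=q-1$ if $p=2$. Then $H^*(G)$ needs a generator in
degree~$\delta$, and has no presentation confined to degrees below~$2\delta$.
\end{lemma}

\begin{proof}
$H^*(G)$ is the ring of invariants of $\F_q^\times$ on $H^*(\F_q)$. It therefore has
as a retract the subring $R$ of $k[x_0,\ldots,x_{f-1}]$ spanned by the monomials
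$\prod x_i^{a_i}$ for which $q-1$ divides $\sum a_ip^i$. Here each $x_i$ has
degree $2$ for odd~$p$, and degree $1$ for $p=2$. It suffices to prove both
statements for~$R$.

The indecomposable monomials of $R$ form a minimal generating set. Among them are
$y_0=x_0^{q-1}$ and $y_1=x_1^{q-1}$, of degree~$\delta$. The identity
\[
y_0y_1=(x_0^{q-1-p}x_1)(x_0^px_1^{q-2})
\]
gives a relation of degree $2\delta$ in which the term $y_0y_1$ occurs. It does not
follow from relations of lower degree, since none of $1$, $y_0$, $y_1$ occurs as a
term in any relation.
\end{proof}

The bound for $p$-groups is also asymptotically sharp as $p$ grows. Let $G$ be
extraspecial of order $p^{2m+1}$ and odd exponent~$p$, with centre
$\langle z\rangle$, and let $E$ be a maximal elementary abelian subgroup. Some
generator of $H^*(G)$ restricts to a $G$-invariant form on $E\otimes k$ which is
nonzero at~$z$. A general line in the direction $z$ contains a $G$-orbit of
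size~$p^m$, so this form has degree at least~$p^m$. The generator thus has degree
at least $2p^m=2\sqrt{|G|/p}$.

We have made no attempt to estimate~$c$, and we do not know the best constant for
any fixed prime.

\subsection*{Other modules}
Lemma~\ref{lemma:koszul} bounds all syzygies, and it applies to more than the ring
itself. By Symonds' theorem it applies to $H^*(H)$ for every $H\leq G$. So it applies
to the Hochschild cohomology $HH^*(kG)$, which as an $H^*(G)$-module is a direct
sum of cohomology rings of centralizers. The proof of
Lemma~\ref{lemma:presentation} then shows that Theorem~\ref{ThmA} holds for
$HH^*(kG)$ with the same~$b$.

It also applies to the essential ideal of a $p$-group $G$ with no direct factor of
order~$p$. Let $d$ be the $p$-rank of the centre. By \S\S1--2 of~\cite{Green}, both
$\Ess(G)$ and $H^*(G)/\Ess(G)$ are free over a polynomial subalgebra on $d$
generators, and $\Ess(G)$ has finite rank. So $H^i_\mm(\Ess(G))$ vanishes for
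$i\neq d$, and embeds in $H^d_\mm(H^*(G))$ for $i=d$. Hence the ideal $\Ess(G)$ is
generated in degrees at most $2\sqrt{|G|}/(\sqrt p-1)$.

\subsection*{Machine computation}
The tests of Carlson~\cite{Carlson} and Benson~\cite{Benson:Dickson} examine a
partial presentation of $H^*(G)$ in order to certify that it is complete.
Theorem~\ref{ThmA} says in advance that the presentation is complete once degree
$2b$ has been reached. For a $p$-group this is the explicit degree
$4\sqrt{|G|}/(\sqrt p-1)$. For a particular group the tests may well succeed
sooner, but by Lemma~\ref{lemma:sharp} no stopping rule that depends only on $p$
and $|G|$ can improve on the order of magnitude.

\end{document}
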